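\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\ls{\lesssim}
\def\eps{\varepsilon}
\def\FL{\Delta^{\alpha/2}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Resolution into waves for fractal Burgers equation]
{Resolution into shocks and rarefactions for fractal Burgers equation with arbitrary flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the large time behaviour of bounded solutions of
$u_t-\Delta^{\alpha/2}u+\partial_{x_1}f(u)=0$ in $\RR^d$, $\alpha\in(1,2)$, with
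different states at $x_1=\pm\infty$. For any locally Lipschitz flux and without
smallness assumptions, the solution resolves, uniformly in space, into viscous shocks,
rarefactions and contact waves. This solves Gelfand's problem for fractional diffusion
and proves the conjectured analogue of the Il'in--Oleinik theorem. We also classify
the travelling waves and show that a generic Lax shock drifts away from its
Rankine--Hugoniot position like $t^{2-\alpha}$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge1$, $\alpha\in(1,2)$ and a locally Lipschitz function $f:\RR\to\RR$. We study
bounded solutions of
\begin{equation}\label{eq:problem}
\left\{\begin{array}{l}
u_t-\FL u+\partial_{x_1}f(u)=0,\qquad t>0,\ x=(x_1,x')\in\RR^d,\\
u(0,x)=u_0(x),
\end{array}\right.
\end{equation}
where $\FL$ is the Fourier multiplier with symbol $-|\xi|^\alpha$. A drift
$b\cdot\nabla f(u)$ with constant $b\in\RR^d$ takes this form after a rotation. The
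model fluxes are $u^2/2$ and $u|u|^q$, $q>0$.

The large time theory of the classical equation rests on four kinds of waves: source
solutions, $N$-waves, rarefactions and viscous shocks. Since the work of Biler, Funaki
and Woyczy\'nski \cite{BFW}, the first three have been carried over to $\alpha<2$. The
self-similar source solution was constructed in \cite{BKW}, and Jakubowski and Serafin
\cite{JS} showed that it is comparable with the stable density, whatever its mass.
Convergence to $N$-waves was proved in \cite{IS}, and to rarefactions in \cite{KMX};
see also \cite{PS}.

Much less is known about shocks. For $\alpha\le1$ there are no smooth shock profiles
\cite{BFW}, and the asymptotics is of another type \cite{AIK,AB}. For $\alpha\in(1,2)$
Chmaj \cite{Ch} constructed a monotone travelling wave of the fractal Burgers equation.
Achleitner and Ueda \cite{AU} proved that, for convex $f$ and $d=1$, such waves are
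stable under perturbations whose primitive is small in $H^2$. Albritton and Beekie
\cite[Section 1]{AB} conjectured that the global stability theorem of Il'in and Oleinik
\cite{IO} remains true for $\alpha\in(1,2)$. They noted that uniqueness and spatial
asymptotics of the waves were missing as well.

If $f$ is not convex, one expects a train of shocks and rarefactions. Its description is
known as Gelfand's problem \cite{Ge}. For $\alpha=2$ it has been treated, under various
assumptions on $f$ and $u_0$, in \cite{We,HS,Ga,KKS}; see the survey \cite{He}. We know
of no result on composite patterns for $\alpha<2$. Here we answer both questions. We
begin with the travelling waves. Put
\[
\cB=\pi^{-1}\Gamma(\alpha-1)\sin(\pi\alpha/2).
\]

\begin{theorem}\label{thm:profile}
If $\varphi(x_1-ct)$ is a bounded nonconstant solution, then $\varphi$ is strictly
monotone. Given $a<b$, such a solution with $\varphi(-\infty)=b$, $\varphi(\infty)=a$
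exists if and only if the function $g(p)=f(a)+c(p-a)-f(p)$ satisfies
\begin{equation}\label{eq:oleinik}
g(b)=0,\qquad g>0\ \text{ on }(a,b).
\end{equation}
It is unique up to translation. If $g(p)\sim\lambda(p-a)^\ell$ as $p\downarrow a$ for
some $\lambda,\ell>0$, then
\begin{equation}\label{eq:tail}
\lambda(\varphi(y)-a)^\ell\sim\cB\,(b-a)\,y^{1-\alpha},\qquad y\to\infty,
\end{equation}
and the analogous statement holds at $b$.
\end{theorem}

Now fix end states $u_->u_+$. The case $u_-<u_+$ reduces to this one by changing the
signs of $x_1$ and $f$. We consider initial data of the form
\begin{equation}\label{eq:H}
u_0(x)=\bar u_0(x_1)+\partial_{x_1}w_0(x),\qquad
u_0,\ \bar u_0,\ w_0\in L^\infty,\qquad \bar u_0(\pm\infty)=u_\pm .
\end{equation}
No rate is prescribed for the limits. The term $\partial_{x_1}w_0$ may be, for instance,
any bounded function with $\sup_{x'}\int|\cdot|\,dx_1<\infty$, or any bounded function
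which is periodic in $x_1$ with mean zero. We write $u_*$ for the step function equal to
$u_\pm$ for $\pm x_1>0$.

Let $I=[u_+,u_-]$ and let $\hat f$ be the least concave majorant of $f$ on $I$. The
components $(a_j,b_j)$ of the set $\{f<\hat f\}$ will be called \emph{gaps}. There are at
most countably many of them. On the $j$-th gap $\hat f$ is affine with some slope $c_j$,
so Theorem \ref{thm:profile} gives a wave $\varphi_j$ from $b_j$ to $a_j$ with speed
$c_j$. We normalize it by $\varphi_j(0)=(a_j+b_j)/2$. Its position $X_j(t,x')$ is defined
as any point at which $u(t,\cdot,x')$ equals $(a_j+b_j)/2$. Next, let
\[
S(c)=\min_{p\in I}\big(cp-f(p)\big),\qquad Z(c)=\{p\in I:\ cp-f(p)=S(c)\}.
\]
The entropy solution of the inviscid equation with data $u_*$ is $u^R(x_1/t)$, where
$u^R(c)=\max Z(c)$ is the left derivative of the concave function $S$. The jump of $u^R$
at $c$ has size
\begin{equation}\label{eq:diam}
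\diam Z(c)=|Z(c)|+\sum_{j:\,c_j=c}(b_j-a_j),
\end{equation}
where $|\cdot|$ is the Lebesgue measure. Removing the jumps, we get the continuous
rarefaction part $r(\xi)=u^R(\xi)+\sum_{c<\xi}\diam Z(c)$. The following theorem is the
principal result of the paper.

\begin{theorem}\label{mainthm}
Let $u_0$ satisfy \eqref{eq:H}. Assume at least one of the conditions
\[
\mathrm{(A)}\ \ |Z(c)|=0\text{ for all }c\in\RR,\qquad\qquad
\mathrm{(B)}\ \ \bar u_0=u_* .
\]
Then, as $t\to\infty$, uniformly in $x\in\RR^d$,
\begin{equation}\label{eq:main}
\begin{split}
u(t,x)=r\Big(\frac{x_1}{t}\Big)&+\sum_j\big[\varphi_j(x_1-X_j(t,x'))-b_j\big]\\
&+\sum_{c:\,|Z(c)|>0}\omega_c\Big(\frac{x_1-ct}{t^{1/\alpha}}\Big)+o(1).
\end{split}
\end{equation}
Each $\omega_c$ is continuous and nonincreasing, with limits $0$ at $-\infty$ and
$-|Z(c)|$ at $+\infty$. For every $j$ we have $X_j=c_jt+o(t)$, and under {\rm(B)}
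\[
X_j=c_jt+\gamma_jt^{1/\alpha}+o(t^{1/\alpha}),
\]
uniformly in $x'$. The functions $\omega_c$ and the numbers $\gamma_j$ depend only on
$\alpha$, $f$ and $u_\pm$. If $i\ne j$ and $c_i=c_j$, then $\gamma_i\ne\gamma_j$.
\end{theorem}

Condition (A) holds for $u^2/2$, for $u|u|^q$ and for every non-affine analytic flux, and
then the last sum in \eqref{eq:main} is empty. Under (B) nothing at all is required of
$f$. The last assertion says that shocks of equal speed repel each other to distances of
order $t^{1/\alpha}$. For a single Lax shock we can say more about the position.

\begin{theorem}\label{thm:lax}
Let $f\in C^1$. Suppose that $(u_+,u_-)$ is a gap, with slope $c$, profile $\varphi$ and
position $X$, and that
\[
\lambda_-=f'(u_-)-c>0,\qquad \lambda_+=c-f'(u_+)>0 .
\]
\begin{enumerate}
\item[(i)] Let $d=1$, and let $u,\tilde u$ be solutions with bounded data such that
$\tilde u_0(\pm\infty)=u_\pm$ and $u_0-\tilde u_0\in L^1$. Then
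\[
\|u(t,\cdot)-\tilde u(t,\cdot-x_0)\|_\infty\to0,\qquad
x_0=\frac1{u_--u_+}\int_\RR(u_0-\tilde u_0)\,dx .
\]
\item[(ii)] Let $d\ge1$ and assume \eqref{eq:H} and {\rm(B)}. Then, uniformly in $x'$,
\[
X=ct+\kappa\,t^{2-\alpha}+o(t^{2-\alpha}),\qquad
\kappa=\frac{\cB}{2-\alpha}\big(\lambda_-^{1-\alpha}-\lambda_+^{1-\alpha}\big).
\]
\end{enumerate}
\end{theorem}

Taking $\tilde u_0=\varphi$ in (i), we get stability of the wave under all bounded
integrable perturbations. For the Burgers flux the solution with data $u_*$ is
antisymmetric about the line $x=ct$, so its position is exactly $ct$. This yields the
conjecture from \cite{AB}.

\begin{cor}
Let $d=1$, $f(u)=u^2/2$ and $u_0\in L^\infty$. If $u_0(\pm\infty)=u_\pm$, then
$\|u(t,\cdot)-\varphi(\cdot-X(t))\|_\infty\to0$. If $u_0-u_*\in L^1$ or
$u_0-\varphi\in L^1$, the same holds with $X(t)$ replaced by $ct+x_0$, where
$(u_--u_+)x_0$ is the integral of that difference.
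\end{cor}

For other fluxes the classical statement, with a constant shift, generally fails for
integrable perturbations of $u_*$. For example, if $f(u)=u|u|^q$ and $u_+=0$, then
$\kappa$ vanishes only for $q=1$.

The Hopf--Cole transform, the profile ODE and zero number arguments are all unavailable
for $\alpha<2$. We use a single pointwise estimate instead. If $v$ is a primitive of $u$,
then $v-tv_t-xv_x$, which measures the failure of hyperbolic self-similarity, is $o(t)$
\emph{even inside the shock layers}. Hence every local limit of $u$ is a travelling wave.
By scaling, this is an estimate for the derivative of $v$ with respect to the viscosity.
The way we obtain it is modelled on the adjoint method of Evans \cite{Ev}, recast as a
maximum principle. A related idea, that the total flux solves the linearized equation, was
used by Gallay and Scheel \cite{GS} for $\alpha=2$, convex $f$ and monotone data. Our
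classification of waves uses the dissipation of the $L^1$ distance, in the spirit of
\cite{OR,FS}.

Section 2 contains the maximum principle and the consequences of the Duhamel formula. The
key estimate is proved in Section 3, and travelling waves are studied in Section 4. In
Section 5 we identify the local limits of $u$ and complete the proof of Theorem
\ref{thm:profile}. Sections 6 and 7 are devoted to Theorems \ref{mainthm} and
\ref{thm:lax}.

\section{Preliminaries}

\subsection{Notation}
We write $A\ls B$ if $A\le CB$ with a constant $C$, and $A\sim B$ if $A/B\to1$. Also,
$\jb x=(1+|x|^2)^{1/2}$, $\partial_1=\partial_{x_1}$ and $v_*(x)=\min(u_-x,u_+x)$, so that
$v_*'=u_*$. Solutions stay within the range of their data (Lemma \ref{lem:reg}), so we may
and do assume that $f$ is globally Lipschitz, with constant $L$. By $K$ we denote a bound
for $|u_0|$ and $|\bar u_0|$.

\subsection{Properties of $\FL$}
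A function $w(t,x)$ is called \emph{regular} if it is $C^1$, $\nabla w$ is locally
Lipschitz in $x$, and $|w|\ls\jb x$ on bounded time intervals. Since $\alpha\in(1,2)$,
$\FL w$ is then given pointwise by the usual singular integral. On functions of $x_1$ alone
it acts as the one-dimensional operator
\[
\FL w(x)=\cA\ \mathrm{p.v.}\!\int_\RR\frac{w(x+y)-w(x)}{|y|^{1+\alpha}}\,dy,
\qquad \cA=\alpha(\alpha-1)\cB .
\]
If $d=1$ and $w_x=\phi$ is bounded and Lipschitz, integration by parts gives
$-\FL w=J[\phi]$, where
\begin{equation}\label{eq:J}
J[\phi](x)=\frac{\cA}{\alpha}\int_0^\infty\frac{\phi(x-y)-\phi(x+y)}{y^{\alpha}}\,dy .
\end{equation}
If in addition $\phi'\in L^1$, then by Fubini's theorem
\begin{equation}\label{eq:J2}
J[\phi](x)=-\cB\int_\RR|x-z|^{1-\alpha}\phi'(z)\,dz .
\end{equation}

\begin{lemma}\label{lem:mp}
Let $w$ be regular for $t_0<t\le t_1$ and continuous up to $t=t_0$, with
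$w(t_0,\cdot)\le0$. If, for some constant $N$, we have $w_t-\FL w\le N|\nabla w|$ at all
points where $w>0$, then $w\le0$.
\end{lemma}

\begin{proof}
Take $\beta\in(1,\alpha)$ and $C$ so large that $\psi=e^{Ct}\jb x^\beta$ satisfies
$\psi_t-\FL\psi>N|\nabla\psi|$. If $w-\eps\psi$ is positive somewhere, it attains its
maximum at a point with $t>t_0$. At that point $w>0$, $\nabla w=\eps\nabla\psi$,
$w_t\ge\eps\psi_t$ and $\FL w\le\eps\FL\psi$, which is a contradiction.
\end{proof}

\subsection{Duhamel formula}
Let $P_t=e^{t\FL}$. By a solution of \eqref{eq:problem} we mean a function, bounded on
bounded time intervals, such that
\begin{equation}\label{eq:duhamel}
u(t)=P_tu_0-\int_0^t\partial_1P_{t-s}f(u(s))\,ds .
\end{equation}
As $\|\nabla P_t\phi\|_\infty\ls t^{-1/\alpha}\|\phi\|_\infty$, Picard iteration gives a
unique global solution. Suppose that $u_0=\partial_1v_0$, where $v_0$ is the sum of a
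Lipschitz function and a bounded one. Then the \emph{potential}
\begin{equation}\label{eq:pot}
v(t)=P_tv_0-\int_0^tP_{t-s}f(u(s))\,ds
\end{equation}
satisfies $\partial_1v=u$. Under \eqref{eq:H} we let $\bar u$ be the one-dimensional
solution with data $\bar u_0$, and we define the potentials $\bar v$ and $v$ by taking
$\bar v_0=\int_0^{x_1}\bar u_0$ and $v_0=\bar v_0+w_0$. The following facts are standard
(cf.\ \cite{DGV,DI}).

\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item[(a)] For $t>0$ every potential is a regular solution of
\begin{equation}\label{eq:HJ}
v_t+f(\partial_1v)=\FL v .
\end{equation}
\item[(b)] Two potentials satisfy $\sup(v-\tilde v)(t)\le\sup(v_0-\tilde v_0)$. Moreover,
$\inf u_0\le u\le\sup u_0$.
\item[(c)] Under \eqref{eq:H} we have $|v-\bar v|\le\|w_0\|_\infty$, and $v_t$,
$\nabla v$, $\nabla^2v$ are bounded for $t\ge1$.
\item[(d)] Let $d=1$ and let $u_\eta,v_\eta$ correspond to the mollifications of $f$ and
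$v_0$ at scale $\eta$. Then all derivatives of $u_\eta$ are bounded on bounded time
intervals, and $|v_\eta-v|\le\eta(K+Lt)$. If $u_0$ is nonincreasing, so is $u(t,\cdot)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:duhamel} to difference quotients and use the singular Gronwall lemma. This
gives $\|\nabla u(t)\|_\infty\ls t^{-1/\alpha}$ on bounded time intervals. By
\eqref{eq:pot}, $\nabla v$ and $\nabla^2v$ are then bounded locally in $t>0$, and (a)
follows. Lemma \ref{lem:mp} gives, for $0<s<t$,
\[
\sup(v-\tilde v)(t)\le\sup(v-\tilde v)(s)\le\sup(v_0-\tilde v_0)+Cs .
\]
Letting $s\to0$ we get the first part of (b). The second part follows by comparing $v$ with
its translates in $x_1$. The first bound in (c) is a case of (b). The other bounds are
obtained by restarting \eqref{eq:duhamel} and \eqref{eq:pot} at time $t-1$. In (d),
smoothness follows by differentiating \eqref{eq:duhamel}, and the bound for $v_\eta-v$ from
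Lemma \ref{lem:mp}. If $u_0$ is nonincreasing, the same lemma applied to
$e^{-Ct}\partial_xu_\eta$ shows that $v_\eta$ is concave in $x$. Hence so is $v$.
\end{proof}

By an \emph{entire solution} we mean a regular solution $V$ of \eqref{eq:HJ} on
$\RR\times\RR^d$ with $V_t,\nabla V,\nabla^2V\in L^\infty$. By (c) and the Arzel\`a--Ascoli
theorem, if $t_n\to\infty$ and $x_n\in\RR^d$, then a subsequence of
\begin{equation}\label{eq:translates}
v(t_n+t,x_n+x)-v(t_n,x_n)
\end{equation}
converges locally uniformly, together with the first derivatives, to an entire solution.
Here $\FL v$ passes to the limit by dominated convergence, because the second differences
of $v$ are bounded by $C\min(|y|,|y|^2)$. The same compactness holds for arbitrary
translates of an entire solution.

\section{Behaviour of the solution along rays}

In this section $d=1$ and $v_0=\int_0^xu_0$. If $u_0(\pm\infty)=u_\pm$, then for every
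$\eps>0$ there is $M$ such that
\begin{equation}\label{eq:Meps}
|v_0(x)-v_*(x)|+|v_0(x)-xu_0(x)|\le M+\eps|x| .
\end{equation}
For $u_0=u_*$ this holds with $M=\eps=0$.

\begin{prop}\label{prop:key}
Assume \eqref{eq:Meps}. For $t\ge1$ and $x\in\RR$,
\[
|v-tS(x/t)|+|v-tv_t-xu|\le C\big(M+\eps(t+|x|)+t^{1/\alpha}\big),
\]
where $C$ depends only on $\alpha$, $K$ and $L$.
\end{prop}

The bound for the first term is Hopf's formula \cite{Ho} combined with the vanishing
viscosity rate of \cite{DI}; we include a direct proof. The second term is the essential
one.

\begin{proof}
Let $h(t,x)=\jb x+(L+\|\FL\jb\cdot\|_\infty)t$, so that $h_t-\FL h\ge L\ge L|h_x|$.

\emph{The first term.} For $p\in I$ the function $px-f(p)t$ solves \eqref{eq:HJ}, and
$px\ge v_*(x)$. By Lemma \ref{lem:mp}, $v\le px-f(p)t+M+\eps h$. Minimizing over $p$ we get
$v\le tS(x/t)+M+\eps h$. For the lower bound take $\rho>0$ and put
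\[
W(t,x)=\min_{p\in I}\big(px-t\hat f(p)+\rho p^2/2\big)\ge tS(x/t).
\]
The minimized function is uniformly convex in $p$. Hence the minimizer $p(t,x)$ is unique,
continuous and $\rho^{-1}$-Lipschitz in $x$, and we have $W_x=p$ and
$W_t=-\hat f(p)\le-f(p)$. By \eqref{eq:J},
\[
W_t+f(W_x)-\FL W\le J[p(t,\cdot)]\le C\rho^{1-\alpha}.
\]
Since $W(0,\cdot)\le v_*+\rho K^2/2$, Lemma \ref{lem:mp} gives
$v\ge W-\rho K^2/2-C\rho^{1-\alpha}t-M-\eps h$. It remains to choose $\rho=t^{1/\alpha}$.

\emph{The second term.} Put $Q=v-tv_t-xu$. Assume first that $f$ and $u_0$ are smooth, as
in Lemma \ref{lem:reg}(d). Let $\cL=\partial_t+f'(u)\partial_x-\FL$ and $J=J[u(t,\cdot)]$.
Differentiating \eqref{eq:HJ} we obtain $\cL u=\cL v_t=0$. From the singular integral we
read off that $\FL(xu)=x\FL u-\alpha J$. Therefore
\[
\cL v=uf'(u)-f(u),\qquad \cL(tv_t)=v_t=-f(u)-J,\qquad \cL(xu)=uf'(u)+\alpha J .
\]
All terms containing $f$ cancel, and we are left with
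\begin{equation}\label{eq:LQ}
\cL Q=(1-\alpha)J .
\end{equation}
On the other hand,
\[
\cL(K^2-u^2)=D,\qquad
D(t,x)=\cA\int_\RR\frac{(u(t,x+y)-u(t,x))^2}{|y|^{1+\alpha}}\,dy .
\]
We split the integral \eqref{eq:J} at $y=\rho$ and use the Cauchy--Schwarz inequality on
$(0,\rho)$. This gives
\[
|J|\ls D^{1/2}\rho^{1-\alpha/2}+\rho^{1-\alpha},\qquad\text{hence}\qquad
|J|\le C_1\big(\rho D+\rho^{1-\alpha}\big),
\]
with $C_1=C_1(\alpha,K)$. So the function
$B=M+\eps h+C_1\big(\rho(K^2-u^2)+\rho^{1-\alpha}t\big)$ satisfies $\cL B\ge|\cL Q|$. Also
$B\ge|Q|$ at $t=0$, by \eqref{eq:Meps}. Lemma \ref{lem:mp} applied to $\pm Q-B$ yields
\begin{equation}\label{eq:Qbound}
|Q|\le M+\eps h+C_1\big(\rho K^2+\rho^{1-\alpha}t\big).
\end{equation}
In the general case we apply this to $v_\eta$. Mollification changes $M$ by $O(\eta)$ and
does not increase $K$ or $L$. By Lemma \ref{lem:reg}(d) the corresponding functions
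$Q_\eta$ tend to $Q$ in the sense of distributions. Thus \eqref{eq:Qbound} holds for $Q$,
and we again take $\rho=t^{1/\alpha}$.
\end{proof}

\section{Travelling waves}

Bounded solutions are Lipschitz in $x$ for $t>0$. Hence, by \eqref{eq:HJ},
$\varphi(x_1-ct)$ is a bounded solution if and only if $\varphi$ is bounded, Lipschitz and,
for some $k\in\RR$,
\begin{equation}\label{eq:profile}
J[\varphi]=g(\varphi),\qquad g(p)=cp+k-f(p).
\end{equation}

We need a localized entropy identity. Let $w$ be bounded and Lipschitz, and suppose that
$F=J[w]$ is Lipschitz too. Put
\[
\mathcal E(w,\zeta)=\frac\cA2\iint
\frac{(w(x)-w(y))(\zeta(x)-\zeta(y))}{|x-y|^{1+\alpha}}\,dx\,dy .
\]
Then $\mathcal E(w,\zeta)=\int F'\zeta$ for $\zeta\in C_c^\infty$, and by approximation for
all Lipschitz $\zeta$ with compact support. For a smooth convex function $\eta$ let
\[
D_\eta(x)=\cA\int
\frac{\eta(w(y))-\eta(w(x))-\eta'(w(x))(w(y)-w(x))}{|x-y|^{1+\alpha}}\,dy\ge0 .
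\]
Fix $\chi\in C_c^\infty(-2,2)$ with $\chi\ge0$ and $\chi=1$ on $[-1,1]$, and let
$\chi_R=\chi(\cdot/R)$. Symmetrization in $x,y$ gives
$\int\chi_RD_\eta=\mathcal E(w,\eta'(w)\chi_R)-\mathcal E(\eta(w),\chi_R)$, that is,
\begin{equation}\label{eq:entropy}
\int\chi_RD_\eta=\int F'\eta'(w)\chi_R+\int\eta(w)\FL\chi_R .
\end{equation}
The last term is $O(R^{1-\alpha})$, because $\|\FL\chi_R\|_1=CR^{1-\alpha}$.

\begin{lemma}\label{lem:sign}
Let $\varphi$ and $\tilde\varphi$ solve \eqref{eq:profile} with the same $g$, and let
$w=\varphi-\tilde\varphi$. If $R^{-1}\int_{-R}^R|w|\to0$ as $R\to\infty$, then $w$ does not
change sign.
\end{lemma}

\begin{proof}
Here $F=g(\varphi)-g(\tilde\varphi)$ and $|F|\ls|w|$. Hence $F\sgn w$ is Lipschitz, with
derivative $F'\sgn w$. We take $\eta(s)=(s^2+\eps^2)^{1/2}$ in \eqref{eq:entropy} and let
$\eps\to0$. By Fatou's lemma and integration by parts,
\[
2\cA\iint_{w(x)w(y)<0}\frac{\chi_R(x)\,|w(y)|}{|x-y|^{1+\alpha}}\,dx\,dy
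\ls\frac1R\int_{-2R}^{2R}|w|+R^{1-\alpha}.
\]
Letting $R\to\infty$, we see that the open set $\{w(x)w(y)<0\}$ is empty.
\end{proof}

\begin{prop}\label{prop:waves}
Every nonconstant solution $\varphi$ of \eqref{eq:profile} is strictly monotone, and $g$
vanishes at $\varphi(\pm\infty)$. Moreover, $g(\varphi)>0$ if $\varphi$ decreases, and
$g(\varphi)<0$ if it increases. The limits determine $\varphi$ up to translation, and
\eqref{eq:tail} holds under the assumption made there.
\end{prop}

\begin{proof}
Take $w=\varphi$ and $\eta(s)=s^2$ in \eqref{eq:entropy}. Then $F'\eta'(w)$ is the
derivative of the bounded function $2\varphi g(\varphi)-2\int_0^\varphi g$. So the
right-hand side is bounded in $R$, and
\[
\iint\frac{(\varphi(x+y)-\varphi(x))^2}{|y|^{1+\alpha}}\,dx\,dy<\infty .
\]
Thus $\varphi(\cdot+y)-\varphi\in L^2$ for almost every $y$. By Lemma \ref{lem:sign} and
continuity, this difference has one sign for every $y$. The two sets
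$\{y>0:\pm(\varphi(\cdot+y)-\varphi)\ge0\}$ cover $(0,\infty)$. They are relatively closed
and stable under addition. One of them accumulates at $0$, and therefore equals
$(0,\infty)$. Hence $\varphi$ is monotone. Say it is nonincreasing, from $b$ to $a$; the
other case is symmetric.

By \eqref{eq:J} and dominated convergence $J[\varphi]\to0$ at $\pm\infty$, so
$g(a)=g(b)=0$. By \eqref{eq:J2},
\begin{equation}\label{eq:Jpos}
g(\varphi(y))=\cB\int|y-z|^{1-\alpha}|\varphi'(z)|\,dz\gtrsim\jb y^{1-\alpha}.
\end{equation}
If $\varphi$ were constant on an interval, the integral would be strictly convex there,
while the left-hand side would be constant. So $\varphi$ is strictly decreasing.

Let $\tilde\varphi$ be another wave with the same limits. The condition $g(a)=g(b)=0$
determines $g$. By Lemma \ref{lem:sign}, $\varphi-\tilde\varphi(\cdot-y)$ has one sign for
each $y$. The set of those $y$ for which it is nonnegative, and the set of those for which
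it is nonpositive, are closed and nonempty, and they cover $\RR$. So they have a common
point, which proves uniqueness.

Finally, $y^{\alpha-2}\int_0^y|s-z|^{1-\alpha}ds$ is bounded in $y>0$ and $z\in\RR$, and it
tends to $1/(2-\alpha)$ as $y\to\infty$. Hence \eqref{eq:Jpos} gives
\[
\int_0^yg(\varphi(s))\,ds\sim\frac{\cB\,(b-a)}{2-\alpha}\,y^{2-\alpha}.
\]
The same is then true with $g(\varphi)$ replaced by the monotone function
$\lambda(\varphi-a)^\ell$. Now \eqref{eq:tail} follows from the monotone density theorem
\cite[Theorem 1.7.2]{BGT}. The other end is treated in the same way.
\end{proof}

\section{Local limits and proof of Theorem \ref{thm:profile}}

To pass from $\bar u$ to $u$ we use a Liouville property, proved by the usual sliding
argument.

\begin{lemma}\label{lem:liouville}
Let $V$ be an entire solution, $e\in\RR^{1+d}$ and $\sigma\in\RR$. If $V(z+se)-V(z)-\sigma s$
is bounded in $z\in\RR^{1+d}$ and $s\in\RR$, then it vanishes identically.
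\end{lemma}

\begin{proof}
It suffices to treat $s=1$, and we may assume that the time component of $e$ is nonnegative.
Let $w=V(\cdot+e)-V-\sigma$ and suppose that $m=\sup w>0$. Replacing $V$ by a limit of its
translates, we may assume that $w(0,0)=m$. The function $\zeta=m-w\ge0$ satisfies
$|\zeta_t-\FL\zeta|\le L|\nabla\zeta|$. At the origin this gives $\FL\zeta=0$, so
$\zeta(0,\cdot)\equiv0$.

We claim that $\zeta(t_1,\cdot)\equiv0$ for each $t_1<0$. If not, choose a nonzero
$\psi\in C_c^\infty$ with $0\le\psi\le\zeta(t_1,\cdot)$. The continuous function
$L|\nabla\psi|-\FL\psi$ is negative wherever $\psi=0$, so it is at most $C\psi$. Lemma
\ref{lem:mp} gives $\zeta\ge e^{-C(t-t_1)}\psi$ for $t\ge t_1$, which is false at $t=0$.

Hence $V(0)-V(-ne)-\sigma n=\sum_{i=1}^nw(-ie)=nm$ for all $n$, contrary to the assumption.
So $w\le0$, and in the same way $w\ge0$.
\end{proof}

We put $Z(\pm\infty)=\{u_\pm\}$; note that $Z(c)=\{u_\pm\}$ for $\pm c>L$. Every $Z(c)$ is
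contained in the contact set $\cC=\{p\in I:f(p)=\hat f(p)\}$.

\begin{prop}\label{prop:local}
Assume \eqref{eq:H}. Let $t_n\to\infty$, and let $x_n\in\RR^d$ satisfy
$x_{n,1}/t_n\to\xi\in[-\infty,\infty]$. Along a subsequence, $u(t_n+t,x_n+x)$ converges
locally uniformly either to a constant from $Z(\xi)$, or to a decreasing wave
$\varphi(x_1-\xi t)$ whose range is a gap of slope $\xi$. The corresponding limit for
$\bar u$ is the same up to translation.
\end{prop}

\begin{proof}
Pass to a subsequence along which the translates \eqref{eq:translates} of $v$ and $\bar v$
converge to entire solutions $V$ and $\bar V$. We first find $\bar V$. By Proposition
\ref{prop:key}, as $t\to\infty$,
\begin{equation}\label{eq:ray}
\bar v_t+\frac{x_1}t\,\bar u-S\Big(\frac{x_1}t\Big)=o(1)\Big(1+\frac{|x_1|}t\Big)
\end{equation}
uniformly in $x_1$. If $\xi=\pm\infty$, we divide by $x_1/t$. Since $\bar v_t$ is bounded and
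$S(c)/c\to u_\pm$ as $c\to\pm\infty$, we get $\partial_1\bar V\equiv u_\pm$.

If $\xi$ is finite, \eqref{eq:ray} gives $\bar V_t+\xi\partial_1\bar V=S(\xi)$. Thus
$\bar V=\Psi(x_1-\xi t)+S(\xi)t$, and $\varphi=\Psi'$ solves \eqref{eq:profile} with
\begin{equation}\label{eq:gxi}
g=g_\xi,\qquad g_\xi(p)=\xi p-f(p)-S(\xi).
\end{equation}
By Proposition \ref{prop:waves}, $\varphi$ is monotone. Given $p>u_-$, there is $C$ such
that $\bar v_0(x_1+s)-\bar v_0(x_1)\le ps+C$ for all $x_1$ and $s\ge0$. By Lemma
\ref{lem:reg}(b) this inequality is inherited by $\bar v(t,\cdot)$, and so by $\Psi$. Hence
$\varphi(\pm\infty)\le u_-$. Similarly $\varphi(\pm\infty)\ge u_+$, so $\varphi$ takes
values in $I$. On $I$ we have $g_\xi\ge0$, with zero set $Z(\xi)$. If $\varphi$ is constant,
then $g_\xi(\varphi)=0$. Otherwise, by Proposition \ref{prop:waves}, $\varphi$ decreases
from $b$ to $a$, where $a,b\in Z(\xi)$ and $g_\xi>0$ on $(a,b)$. This means that $(a,b)$ is
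a gap of slope $\xi$.

In all cases $\bar V=\Psi(x_1-ct)+\sigma t$ for some finite $c$ and $\sigma$. By Lemma
\ref{lem:reg}(c), $V-\bar V$ is bounded. We apply Lemma \ref{lem:liouville} in the
directions of $x'$ and in the direction $(1,c,0,\dots,0)$. It follows that
$V=\tilde\Psi(x_1-ct)+\sigma t$, with $\tilde\Psi-\Psi$ bounded. So $\tilde\Psi'$ solves
\eqref{eq:profile}, is monotone, and has the same limits as $\Psi'$. By Proposition
\ref{prop:waves} it is a translate of $\Psi'$.
\end{proof}

For fixed $t>0$ the difference $v(t,\cdot)-\bar v_0$ is bounded, so $v/x_1\to u_\pm$ as
$x_1\to\pm\infty$. Therefore $u(t,\cdot,x')$ takes every value in $(u_+,u_-)$. In
particular, the positions $X_j(t,x')$ exist.

\begin{proof}[{\bf Proof of Theorem \ref{thm:profile}}]
In view of Proposition \ref{prop:waves}, only existence remains to be shown. Assume
\eqref{eq:oleinik} and take $d=1$, $u_-=b$, $u_+=a$, $u_0=u_*$. Then $\cC=\{a,b\}$. Apply
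Proposition \ref{prop:local} at points where $u=(a+b)/2$. The limit is not a constant from
$\cC$, so it is a wave from $b$ to $a$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

Let $\pi_j(p)=\min(\max(p,a_j),b_j)$. The first lemma isolates the $j$-th shock. It needs
neither (A) nor (B).

\begin{lemma}\label{lem:shock}
Assume \eqref{eq:H}. For every $j$, as $t\to\infty$, uniformly in $x$,
\[
\pi_j(u(t,x))-\varphi_j(x_1-X_j(t,x'))\to0,\qquad X_j(t,x')/t\to c_j .
\]
\end{lemma}

\begin{proof}
We drop $j$ and $x'$ from the notation; all statements are uniform in $x'$. Fix
$p\in(a,b)$. Since $p\notin\cC$, Proposition \ref{prop:local} shows that, uniformly over the
points $z$ with $u(t,z)=p$,
\begin{equation}\label{eq:level}
z/t\to c,\qquad u(t,z+s)\to\varphi(\varphi^{-1}(p)+s)\quad\text{locally uniformly in }s .
\end{equation}
We claim that for large $t$
\begin{equation}\label{eq:cross}
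u(t,z)=p\quad\Longrightarrow\quad u(t,z+s)<p<u(t,z-s)\ \text{ for all }s\ge1 .
\end{equation}
For $1\le s\le2$ this follows from \eqref{eq:level}. Suppose that $y$ is the first point of
$[z+1,\infty)$ with $u(t,y)=p$. Then $y>z+2$ and $u<p$ on $[z+1,y)$. But the case $s=1$,
applied at $y$, gives $u(t,y-1)>p$, a contradiction. The left side is symmetric.

Given a small $\eps>0$, take $R$ with $\varphi(R)<a+\eps$ and $\varphi(-R)>b-\eps$. On
$|x_1-X|\le R+1$ the assertion follows from \eqref{eq:level}. Moreover, for large $t$ the
function $u$ takes the values $b-\eps$ and $a+\eps$ in $(X-R,X+R)$. By \eqref{eq:cross},
$u<a+\eps$ for $x_1\ge X+R+1$, and $u>b-\eps$ for $x_1\le X-R-1$. On these half-lines
$|\pi(u)-\varphi(x_1-X)|\le\eps$.
\end{proof}

Next we collapse the gaps. Define the continuous nondecreasing function
\[
\Theta(p)=p-\sum_j\big(\pi_j(p)-b_j\big),\qquad p\in\RR .
\]
For $p\in I$ we have $\Theta(p)=u_--|\cC\cap[p,u_-]|$. So $\Theta$ is constant on each gap,
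and it increases by $|Z(c)|$ across the interval $[\min Z(c),\max Z(c)]$. The gaps lying
above $\max Z(\xi)$ are exactly those with $c_j<\xi$. Hence, by \eqref{eq:diam},
\begin{equation}\label{eq:Theta}
\Theta(\max Z(\xi))=r(\xi)-\sum_{c<\xi}|Z(c)| .
\end{equation}
Let $\bar X_j(t)$ be the positions for $\bar u$. The last assertion of Proposition
\ref{prop:local} implies that, uniformly in $x$,
\begin{equation}\label{eq:bar}
\Theta(u)-\Theta(\bar u)\to0,\qquad X_j-\bar X_j=O(1),\qquad t\to\infty .
\end{equation}
Indeed, $\Theta$ is constant on the range of each local limit. Also, $\bar u(t,X_j)$ stays
in a compact subset of $(a_j,b_j)$ for large $t$, so the second relation follows from Lemma
\ref{lem:shock} applied to $\bar u$.

The next lemma describes the diffusive scale.

\begin{lemma}\label{lem:diffusive}
Let $d=1$, $u_0=u_*$ and $c\in\RR$. There is a nonincreasing function $U_c$ with
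$U_c(-\infty)=\max Z(c)$ and $U_c(\infty)=\min Z(c)$ such that
\[
u(t,ct+t^{1/\alpha}y)\to U_c(y),\qquad t\to\infty,
\]
at every continuity point $y$ of $U_c$. No interval $(U_c(y+),U_c(y-))$ meets $Z(c)$.
\end{lemma}

\begin{proof}
Here $u$ is nonincreasing in $x$ and takes values in $I$. For $\mu\ge1$ put
\[
v^\mu(t,y)=\mu^{-1/\alpha}\big(v(\mu t,c\mu t+\mu^{1/\alpha}y)-\mu tS(c)\big).
\]
With $g_c$ as in \eqref{eq:gxi},
\[
v^\mu_t-\FL v^\mu=\mu^{1-1/\alpha}g_c(v^\mu_y),\qquad v^\mu(0,\cdot)=v_* .
\]
Since $g_c\ge0$ on $I$, Lemma \ref{lem:mp} shows that $v^\mu$ is nondecreasing in $\mu$. By
Proposition \ref{prop:key} with $M=\eps=0$, the function $v^\mu(1,y)$ is within a constant
of
\[
\mu^{1-1/\alpha}\big(S(c+\mu^{1/\alpha-1}y)-S(c)\big),
\]
and this tends to $\min_{p\in Z(c)}py$. So $v^\mu(1,\cdot)$ converges to a concave function
which is at bounded distance from $\min_{p\in Z(c)}py$. Let $U_c$ be its derivative. The
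derivatives of concave functions converge at the points where the limit is differentiable.
This gives all assertions but the last one.

Suppose that $U_c(y_0+)<p<U_c(y_0-)$ for some $p\in Z(c)$, and let
$\delta=U_c(y_0-)-U_c(y_0+)$. The function
\[
N(t)=\max_x\big(v(t,x)-px+f(p)t\big)
\]
is Lipschitz for $t\ge1$. Let $x(t)$ be a maximum point, so that $u(t,x(t))=p$. By
\eqref{eq:HJ},
\[
N'(t)=v_t(t,x(t))+f(p)=-J[u(t,\cdot)](x(t))\qquad\text{for a.e. }t .
\]
Fix $\eta>0$. For large $t$ the interval $ct+t^{1/\alpha}(y_0-\eta,y_0+\eta)$ contains
$x(t)$, and $u$ drops on it by at least $\delta/2$. By \eqref{eq:J2},
$-N'(t)\ge\frac12\cB\delta(2\eta)^{1-\alpha}t^{1/\alpha-1}$. As $\eta$ is arbitrary,
$t^{-1/\alpha}N(t)\to-\infty$. However, $N(t)\ge v(t,ct)-tS(c)\ge-Ct^{1/\alpha}$ by
Proposition \ref{prop:key}, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{mainthm}}]
By Lemma \ref{lem:diffusive}, every jump of $U_c$ lies within the closure of one gap. Hence
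\[
\omega_c(y)=\Theta(U_c(y))-\Theta(\max Z(c))
\]
is continuous and nonincreasing, with limits $0$ and $-|Z(c)|$. It vanishes if $|Z(c)|=0$.
We have $u=\Theta(u)+\sum_j(\pi_j(u)-b_j)$ and $\sum_j(b_j-a_j)<\infty$. So, by Lemma
\ref{lem:shock} and \eqref{eq:bar}, formula \eqref{eq:main} will follow once we show that
\begin{equation}\label{eq:rest}
\Theta(\bar u(t,x))-r\Big(\frac xt\Big)-\sum_c\omega_c\Big(\frac{x-ct}{t^{1/\alpha}}\Big)\to0
\end{equation}
uniformly in $x\in\RR$.

It is enough to check \eqref{eq:rest} along sequences with $t_n\to\infty$,
$x_n/t_n\to\xi\in[-\infty,\infty]$ and $\bar u(t_n,x_n)\to p$. By Proposition
\ref{prop:local}, $\min Z(\xi)\le p\le\max Z(\xi)$. Since $\sum_c|Z(c)|<\infty$, dominated
convergence and \eqref{eq:Theta} give
\[
r\Big(\frac{x_n}{t_n}\Big)+\sum_{c\ne\xi}\omega_c\Big(\frac{x_n-ct_n}{t_n^{1/\alpha}}\Big)
\to\Theta(\max Z(\xi)).
\]
If $|Z(\xi)|=0$, this limit equals $\Theta(p)$ and we are done. This settles the case (A).

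If $|Z(\xi)|>0$, then (B) holds and $\xi$ is finite. We may assume that
$(x_n-\xi t_n)t_n^{-1/\alpha}\to y\in[-\infty,\infty]$, and we have to show that
$\Theta(p)=\Theta(U_\xi(y))$. As $\bar u$ is monotone, Lemma \ref{lem:diffusive} gives
$p\le U_\xi(y')$ for all continuity points $y'<y$, and $p\ge U_\xi(y')$ for all continuity
points $y'>y$. For finite $y$ the claim follows from the continuity of $\Theta\circ U_\xi$.
For $y=\pm\infty$ it follows from $\min Z(\xi)\le p\le\max Z(\xi)$. This proves
\eqref{eq:rest}.

It remains to locate the shocks under (B). Let $\gamma\in[-\infty,\infty]$ be a limit point
of $(\bar X_j(t)-c_jt)t^{-1/\alpha}$. By Lemmas \ref{lem:shock} and \ref{lem:diffusive},
$U_{c_j}\ge b_j$ almost everywhere on $(-\infty,\gamma)$, and $U_{c_j}\le a_j$ almost
everywhere on $(\gamma,\infty)$. This determines $\gamma=\gamma_j$ uniquely. It is finite,
because $U_{c_j}(-\infty)\ge b_j$ and $U_{c_j}(\infty)\le a_j$. Two gaps of the same slope
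$c$ are separated by a point of $Z(c)$, so $U_c$ cannot cross both in one jump. Thus the
corresponding numbers $\gamma_i,\gamma_j$ differ. By \eqref{eq:bar}, $X_j$ has the same
expansion as $\bar X_j$.
\end{proof}

\section{Proof of Theorem \ref{thm:lax}}

We pass to the moving frame and subtract a constant from $f$. Thus we may assume that $c=0$
and $f=-g$, with $g(u_\pm)=0$ and $g>0$ on $(u_+,u_-)$. Put $\delta=u_--u_+$. Condition (A)
holds, and Theorem \ref{mainthm} states that
\begin{equation}\label{eq:single}
u(t,x)-\varphi(x_1-X(t,x'))\to0\quad\text{uniformly in }x .
\end{equation}

\begin{proof}[{\bf Proof of (i)}]
The data $u_0$ satisfy \eqref{eq:H} with $\bar u_0=\tilde u_0$. So \eqref{eq:single} holds
for both solutions, and by \eqref{eq:bar} their positions $X,\tilde X$ stay at bounded
distance. We replace $\tilde u$ by $\tilde u(t,\cdot-x_0)$. By the choice of $x_0$, the
potentials may then be normalized so that $z=v-\tilde v$ satisfies $z(0,\pm\infty)=0$. The
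function $z$ is bounded and solves
\[
z_t+\theta z_x=\FL z,\qquad \theta=\int_0^1f'(su+(1-s)\tilde u)\,ds .
\]
It suffices to show that $\|z(t)\|_\infty\to0$, because $z_x=u-\tilde u$ is uniformly
Lipschitz for $t\ge1$.

Let $\beta(y)=\jb y^{-1/2}$, so that $|\FL\beta|\ls\jb y^{-1/2-\alpha}$. Comparison with
$\eps+C_\eps e^{Ct}\beta(x)$ shows that $z(t,\pm\infty)=0$ for all $t$. By Proposition
\ref{prop:local}, $u(t+s,X(t))\to\varphi(0)$ uniformly in $s\in[0,1]$. Hence
$X(t+s)-X(t)\to0$, by \eqref{eq:single}. So the piecewise linear interpolation $Y$ of $X$ at
integer times satisfies $Y'\to0$ and $Y-X\to0$.

Write $y=x-Y(t)$. By \eqref{eq:single} there are $R$ and $T$ such that
$(\theta-Y')\sgn y\le-\frac12\min(\lambda_-,\lambda_+)$ for $|y|\ge R$, $t\ge T$. We have
$|\beta'|\sim\frac12|y|^{-3/2}$ and $\alpha>1$. Therefore, after enlarging $R$,
\[
(\partial_t+\theta\partial_x-\FL)\,\beta(x-Y(t))\ge0,\qquad |y|\ge R,\ t\ge T .
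\]
Given $\eps>0$, choose $N$ such that $|z|\le\eps+N\beta(y)$ for $t=T$, and also for
$|y|\le R$, $t\ge T$. By Lemma \ref{lem:mp}, applied on successive unit time intervals, this
inequality holds everywhere for $t\ge T$. So $|z|\le2\eps$ for $|y|\ge R_\eps$, with
$R_\eps$ independent of $t$. Finally,
\[
z_x=\varphi(x-X)-\varphi(x-\tilde X)+o(1),
\]
and the main term has one sign. Hence $|z|\le2\eps+o(1)$ for $|y|\le R_\eps$ as well.
\end{proof}

\begin{proof}[{\bf Proof of (ii)}]
By \eqref{eq:bar} we may assume that $d=1$ and $u_0=u_*$. We construct sub- and
supersolutions of \eqref{eq:HJ}. Let $\Psi(y)=\int_0^y\varphi$. By \eqref{eq:tail},
\[
\Psi(y)=v_*(y)+(k_\pm+o(1))|y|^{2-\alpha},\quad y\to\pm\infty,\qquad
k_\pm=\frac{\cB\delta}{(2-\alpha)\lambda_\pm}.
\]
Fix $\sigma>0$, $\sigma\ne1$, and put $\Psi_\sigma(y)=\sigma^{-1}\Psi(\sigma y)$,
$\varphi_\sigma=\Psi_\sigma'$. By scaling,
\begin{equation}\label{eq:room}
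f(\varphi_\sigma)+J[\varphi_\sigma]=(\sigma^{\alpha-1}-1)\,g(\varphi_\sigma),
\end{equation}
and $g(\varphi_\sigma)\gtrsim\jb y^{1-\alpha}$ by \eqref{eq:Jpos}. For large $t$ and
$\pm y\ge-1$ define
\[
Y(t)=\sigma^{-\alpha}\kappa t^{2-\alpha},\qquad
G_\pm(t,y)=u_\pm Y(t)-\sigma^{-\alpha}k_\pm(\lambda_\pm t\pm y)^{2-\alpha}.
\]
The value of $\kappa$ is exactly the one for which $G_+(t,0)=G_-(t,0)$. We denote this
common value by $\sigma^{-\alpha}\kappa_0t^{2-\alpha}$; the constant $\kappa_0$ does not
depend on $\sigma$. Let $G=\chi G_++(1-\chi)G_-$, where $\chi(y)$ is smooth, $\chi=0$ for
$y\le-1$ and $\chi=1$ for $y\ge1$. Since $G_+-G_-=O(t^{1-\alpha})$ for $|y|\le1$,
\[
|G_y|\ls(t+|y|)^{1-\alpha},\qquad
|G_{yy}|\ls(t+|y|)^{-\alpha}+t^{1-\alpha}\mathbf 1_{|y|\le1}.
\]
We insert the second bound into \eqref{eq:J2}, treating separately $|z-y|\le\jb y/2$ and
$|z-y|>\jb y/2$. This gives
\begin{equation}\label{eq:JG}
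|J[G_y](y)|\ls t^{1-\alpha}\jb y^{1-\alpha}.
\end{equation}

Let $W(t,x)=\Psi_\sigma(y)+G(t,y)$, where $y=x-Y(t)$. By \eqref{eq:room},
\[
W_t+f(W_x)-\FL W=(\sigma^{\alpha-1}-1)\,g(\varphi_\sigma)+E,
\]
where
\[
E=G_t-Y'(\varphi_\sigma+G_y)+f(\varphi_\sigma+G_y)-f(\varphi_\sigma)+J[G_y].
\]
On bounded sets of $y$ we have $E=O(t^{1-\alpha})$. For $\pm y\ge1$ we have
$G_t=u_\pm Y'-f'(u_\pm)G_y$, and therefore
\[
E=-Y'(\varphi_\sigma-u_\pm+G_y)
+\big[f(\varphi_\sigma+G_y)-f(\varphi_\sigma)-f'(u_\pm)G_y\big]+J[G_y].
\]
The first and the last term are $O(t^{1-\alpha}\jb y^{1-\alpha})$, by \eqref{eq:tail} and
\eqref{eq:JG}. Since $f\in C^1$, the bracket is $o(|G_y|)$ as $t,|y|\to\infty$. Altogether,
$\sup_y\jb y^{\alpha-1}|E|\to0$ as $t\to\infty$. So there is $T$ such that, for $t\ge T$,
$W$ is a supersolution if $\sigma>1$ and a subsolution if $\sigma<1$.

The difference $v(T,\cdot)-v_*$ is bounded. Hence
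\[
W(T,x)-v(T,x)=\big(\sigma^{-\alpha}(\sigma-1)k_\pm+o(1)\big)|x|^{2-\alpha},
\qquad x\to\pm\infty .
\]
By Lemma \ref{lem:mp}, for $t\ge T$ we have $v\le W+C$ if $\sigma>1$, and $v\ge W-C$ if
$\sigma<1$. For every $s\in\RR$,
\[
t^{\alpha-2}W(t,st^{2-\alpha})\to v_*(s-\sigma^{-\alpha}\kappa)+\sigma^{-\alpha}\kappa_0 .
\]
Letting $\sigma\to1$ from both sides, we obtain
$t^{\alpha-2}v(t,st^{2-\alpha})\to v_*(s-\kappa)+\kappa_0$. As $v$ is concave in $x$, it
follows that $u(t,st^{2-\alpha})\to u_*(s-\kappa)$ for $s\ne\kappa$. Since $u$ is monotone,
this means that $t^{\alpha-2}X(t)\to\kappa$.
\end{proof}

\begin{rem}
Theorem \ref{mainthm} relies on compactness and gives no rate for the error in
\eqref{eq:main}. If both (A) and (B) fail, Proposition \ref{prop:local} and Lemma
\ref{lem:shock} still describe all local limits and all shocks, but we do not identify the
contact waves.
\end{rem}

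\begin{thebibliography}{99}
\bibitem{AU} F. Achleitner, Y. Ueda, Asymptotic stability of traveling wave solutions for
nonlocal viscous conservation laws with explicit decay rates, arXiv:1712.05199.
\bibitem{AB} D. Albritton, R. Beekie, Long-time behavior of scalar conservation laws with
critical dissipation, arXiv:2010.09065.
\bibitem{AIK} N. Alibaud, C. Imbert, G. Karch, Asymptotic properties of entropy solutions to
fractal Burgers equation, \emph{SIAM J. Math. Anal.} 42 (2010).
\bibitem{BFW} P. Biler, T. Funaki, W. A. Woyczy\'nski, Fractal Burgers equations,
\emph{J. Differential Equations} 148 (1998).
\bibitem{BKW} P. Biler, G. Karch, W. A. Woyczy\'nski, Critical nonlinearity exponent and
self-similar asymptotics for L\'evy conservation laws, \emph{Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire} 18 (2001).
\bibitem{BGT} N. H. Bingham, C. M. Goldie, J. L. Teugels, \emph{Regular Variation},
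Cambridge University Press, 1987.
\bibitem{Ch} A. Chmaj, Existence of travelling waves in the fractional Burgers equation,
\emph{Bull. Aust. Math. Soc.} 97 (2018).
\bibitem{DGV} J. Droniou, T. Gallou\"et, J. Vovelle, Global solution and smoothing effect
for a non-local regularization of a hyperbolic equation, \emph{J. Evol. Equ.} 3 (2003).
\bibitem{DI} J. Droniou, C. Imbert, Fractal first-order partial differential equations,
\emph{Arch. Ration. Mech. Anal.} 182 (2006).
\bibitem{Ev} L. C. Evans, Adjoint and compensated compactness methods for Hamilton--Jacobi
PDE, \emph{Arch. Ration. Mech. Anal.} 197 (2010).
\bibitem{FS} H. Freist\"uhler, D. Serre, $L^1$ stability of shock waves in scalar viscous
conservation laws, \emph{Comm. Pure Appl. Math.} 51 (1998).
\bibitem{GS} Th. Gallay, A. Scheel, Viscous shocks and long-time behavior of scalar
conservation laws, arXiv:2306.13341.
\bibitem{Ga} A. V. Gasnikov, Convergence in the form of a solution to the Cauchy problem for
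a quasilinear parabolic equation with a monotone initial condition to a system of waves,
\emph{Comput. Math. Math. Phys.} 48 (2008).
\bibitem{Ge} I. M. Gelfand, Some problems in the theory of quasi-linear equations,
\emph{Uspekhi Mat. Nauk} 14 (1959).
\bibitem{He} G. M. Henkin, Burgers type equations, Gelfand's problem and Schumpeterian
dynamics, \emph{J. Fixed Point Theory Appl.} 11 (2012).
\bibitem{HS} G. M. Henkin, A. A. Shananin, Asymptotic behavior of solutions of the Cauchy
problem for Burgers type equations, \emph{J. Math. Pures Appl.} 83 (2004).
\bibitem{Ho} E. Hopf, Generalized solutions of non-linear equations of first order,
\emph{J. Math. Mech.} 14 (1965).
\bibitem{IS} L. I. Ignat, D. Stan, Asymptotic behavior of solutions to fractional
diffusion-convection equations, \emph{J. London Math. Soc.} 97 (2018).
\bibitem{IO} A. M. Il'in, O. A. Oleinik, Asymptotic behavior of solutions of the Cauchy
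problem for some quasi-linear equations for large values of the time, \emph{Mat. Sb.} 51
(1960).
\bibitem{JS} T. Jakubowski, G. Serafin, Stable estimates for source solution of critical
fractal Burgers equation, \emph{Nonlinear Anal.} 130 (2016).
\bibitem{KKS} M.-J. Kang, B. Kwon, W. Shim, Uniform stability of degenerate Oleinik shock
and rarefaction waves under large perturbations, arXiv:2609.26351.
\bibitem{KMX} G. Karch, C. Miao, X. Xu, On convergence of solutions of fractal Burgers
equation toward rarefaction waves, \emph{SIAM J. Math. Anal.} 39 (2008).
\bibitem{OR} S. Osher, J. Ralston, $L^1$ stability of travelling waves with applications to
convective porous media flow, \emph{Comm. Pure Appl. Math.} 35 (1982).
\bibitem{PS} T. Phan, A. G. Stefanov, Optimal decay exponents for fractional Burgers
rarefaction waves, arXiv:2610.42125.
\bibitem{We} H. F. Weinberger, Long-time behavior for a regularized scalar conservation law
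in the absence of genuine nonlinearity, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}
7 (1990).
\end{thebibliography}

\end{document}
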